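\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Good}{\operatorname{Good}}
\newcommand{\Build}{\operatorname{Build}}
\newcommand{\Rlin}{\mathrm{R(lin)}}
\newcommand{\RCP}{\mathrm{R(CP)}}
\newcommand{\RLA}{\mathrm{R(LA)}}

\begin{document}
\title{Eliminating Large Coefficients from Resolution over Linear Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Raz and Tzameret showed that $\Rlin$, resolution over linear equations with coefficients written in unary, simulates cutting planes and resolution over cutting planes, provided that the simulated proofs have polynomially bounded coefficients. We remove this restriction. A size $S$ cutting planes refutation of a CNF formula, with arbitrary coefficients written in binary, yields an $\Rlin$ refutation of size $S^{O(1)}$. A size $S$ refutation in Kraj\'{\i}\v{c}ek's system $\RCP$, in Stabbing Planes, or in resolution over congruences to an arbitrary modulus yields an $\Rlin$ refutation of size $2^{O(\log^3 S\log\log S)}$.
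\end{abstract}

\section{Introduction}

Reasoning about linear constraints over the integers is central to combinatorial optimization and to formal verification. Integer programming solvers, pseudo-Boolean solvers and SMT solvers all combine linear inequalities, round the results and split into cases. In proof complexity the first two operations are modeled by \emph{cutting planes}~\cite{CCT}. Adding case splits and the reuse of learned disjunctions gives Kraj\'{\i}\v{c}ek's system $\RCP$~\cite{Kra}, whose lines are disjunctions of linear inequalities.

A recurring difficulty with these systems is the size of their numbers. Coefficients can double at each step, so a short refutation of a CNF formula may contain exponentially large integers even though the formula contains none. Many arguments apply only when the coefficients are polynomially bounded, and the restricted systems $\mathrm{CP}^*$ and $\mathrm{R(CP^*)}$ have been studied separately since the 1990s~\cite{BPR,Kra}. The restriction is not always harmless: large coefficients provably help cutting planes when length and space are bounded together~\cite{dRMNPRV}. This raises the question of what a proof system with small coefficients needs in order to reproduce reasoning with large ones.

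A natural candidate is Raz and Tzameret's system $\Rlin$~\cite{RT}. Its lines are disjunctions of linear equations with integer coefficients written in unary, and its main rule adds or subtracts two equations. It has no rounding rule and no extension variables. Raz and Tzameret proved that it polynomially simulates $\mathrm{R(CP^*)}$. Their simulation replaces an inequality $F\ge0$ by the disjunction of the equations $F=0,F=1,F=2,\ldots$ over the range of $F$. When the coefficients are large, this disjunction is exponentially long and even one of its equations is too large to write down. As far as we know, it has remained open whether the restriction is needed, even for simulating cutting planes alone.

We show that it is not needed. We give $S^{O(1)}$ size $\Rlin$ refutations for all CNF formulas that have size $S$ cutting planes refutations, and $2^{O(\log^3S\log\log S)}$ size $\Rlin$ refutations for all that have size $S$ refutations in $\RCP$. Neither result restricts the coefficients of the given proof. The second also covers Stabbing Planes, which is equivalent to tree-like $\RCP$~\cite{SP}, and resolution over linear congruences to exponentially large moduli. In particular, any exponential lower bound for $\Rlin$ on CNF formulas will apply to all of these systems.

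For cutting planes, we certify the sign of a large linear form using narrow \emph{strips} of the binary digits of its coefficients. This does not suffice for $\RCP$, since a line with many inequalities has exponentially many combinations of certificates. We therefore hash the strips so that the sign of every form can be read from a few small equations. No fixed hash function works for all assignments, so the refutation must itself prove that one exists for the assignment at hand. It does so using the weak pigeonhole principle.

\paragraph{Related work}
The closest earlier result is the simulation of $\mathrm{R(CP^*)}$ in~\cite{RT}, and our Proposition~\ref{prop:program} uses the same method of enumerating the values of a small linear form. Large coefficients were previously handled by systems that can name the bits of a sum. Goerdt~\cite{Goe} simulated cutting planes in Frege systems, and Impagliazzo, Mouli and Pitassi~\cite{IMP} did so in polynomial calculus with constantly many layers of extension variables.

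Part and Tzameret~\cite{PT} proved exponential lower bounds for resolution over linear equations with rational coefficients. Their hard instance is an equation with large coefficients rather than a CNF formula. When the input is a CNF formula and the proof uses only equations over the rationals, large coefficients are easy to remove by reducing the whole proof modulo a suitable small prime. Inequalities do not survive such a reduction.

Several of our tools are known. Beame and Liew~\cite{BL} gave short resolution proofs of multiplier identities using \emph{critical strips}, windows of logarithmically many columns into which the lower columns send only a bounded carry. Our strips are a version of these for linear forms. Similar windows appear in simulations of large weights in threshold circuits~\cite{GHR,Hof}. Deciding a threshold by binary search with hashing goes back to Nisan~\cite{Nis}, and we shorten our list of hash functions by Newman's sampling argument~\cite{New}. The weak pigeonhole argument that we use is due to Paris, Wilkie and Woods~\cite{PWW}; see~\cite{MPW} for a propositional version and~\cite{Jer,Kor} for the formulation with trees.

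\paragraph{Roadmap:}
Section~\ref{sec:prelim} defines the proof systems and the branching programs that we use to describe refutations. Section~\ref{sec:cp} gives the polynomial simulation of cutting planes, and Section~\ref{sec:rcp} gives the quasipolynomial simulation of $\RCP$. Section~\ref{sec:other} applies these results to congruences and to Lov\'asz--Schrijver proofs.

\section{Notation and Preliminaries}
\label{sec:prelim}

Variables $x=(x_1,\ldots,x_n)$ range over $\{0,1\}^n$ and logarithms are to base $2$. A \emph{form} is an expression $F=a_0+\sum_{i=1}^na_ix_i$ with integer coefficients. Its \emph{weight} is $\wt(F)=\sum_{i=0}^n|a_i|$. We identify the literals $x_i$ and $\bar x_i$ with the forms $x_i$ and $1-x_i$. Disjunctions are treated as sets, and a \emph{refutation} is a derivation of the empty disjunction.

\begin{definition}
A line of $\Rlin$ is a disjunction of equations $F=0$. The axioms are the lines $(x_i=0)\vee(x_i-1=0)$ and the clauses of the input CNF formula $\phi$, with $x_i$ written as $x_i-1=0$ and $\bar x_i$ as $x_i=0$. From $A\vee(F=0)$ and $B\vee(G=0)$ we may derive $A\vee B\vee(F+G=0)$ or $A\vee B\vee(F-G=0)$. We may also add a disjunct (\emph{weakening}) or delete a disjunct $k=0$ in which $k$ is a nonzero constant. The size of a proof is its total length with all integers written in \emph{unary}.
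\end{definition}

It is convenient to simulate a single system that has both equations and inequalities.

\begin{definition}
A line of $\RLA$, resolution over linear arithmetic, is a disjunction of \emph{atoms} $F\ge0$ and $F=0$. The axioms are:
\begin{enumerate}
\item[(A1)] $x_i\ge0$, \ $1-x_i\ge0$, \ and $(x_i=0)\vee(x_i-1=0)$.
\item[(A2)] $(F\ge0)\vee(-F-1\ge0)$ for any form $F$.
\item[(A3)] For each clause $\bigvee_j\ell_j$ of $\phi$, the line $\sum_j\ell_j-1\ge0$, the line $\bigvee_j(\ell_j-1\ge0)$, and the $\Rlin$ encoding of the clause.
\end{enumerate}
From $A\vee\alpha$ and $B\vee\beta$ we may derive $A\vee B\vee\gamma$ whenever $\alpha,\beta\vdash\gamma$ is one of the following. For rules with one premise we take the two lines to be the same.
\begin{enumerate}
\item[(R1)] $F\ge0,\ G\ge0\ \vdash\ aF+a'G\ge0$ for integers $a,a'\ge0$.
\item[(R2)] $F=0,\ G=0\ \vdash\ aF+a'G=0$ for integers $a,a'$.
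\item[(R3)] $aF+r\ge0\ \vdash\ F\ge0$ for integers $0\le r<a$.
\item[(R4)] $F=0\ \vdash\ \pm F\ge0$, \ and \ $F\ge0,\ -F\ge0\ \vdash\ F=0$.
\end{enumerate}
We may also weaken a line or delete a false atom whose form is constant. The size of a proof is its total length with all integers, including those in the rules applied, written in \emph{binary}. Its \emph{width} is the largest number of atoms in a line.
\end{definition}

The fragment without equations is $\RCP$, and the width one fragment of $\RCP$ is cutting planes. We will describe $\Rlin$ refutations from the top down, as branching programs that remember a set of facts about an assignment.

\begin{definition}
In a \emph{linear decision tree}, each internal node is labeled by a form $F$ and has one child for each integer $v$ with $|v|\le\wt(F)$. An assignment $x$ follows the child $v=F(x)$, and the leaves are labeled by outputs. The \emph{cost} of the tree is the maximum, over all paths, of the sum of $\log(2\wt(F)+1)$ over the forms on the path. A \emph{test} $T$ is a tree with Boolean outputs, and $\neg T$ is the same tree with its outputs flipped.
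\end{definition}

We omit nodes labeled by the zero form. A tree of cost $c$ has at most $2^c$ leaves. If we evaluate several trees in turn, even adaptively, then their costs add.

\begin{definition}
A \emph{program} for $\phi$ is a directed acyclic graph with one source, in which each node is labeled by a set $\Gamma$ of tests. The source is labeled $\emptyset$. Each node is of one of four kinds.
\begin{enumerate}
\item A \emph{branch} on a test $T$ has children labeled $\Gamma\cup\{T\}$ and $\Gamma\cup\{\neg T\}$.
\item A \emph{forget} node has one child, labeled by a subset of $\Gamma$.
\item A \emph{conflict} is a sink at which some set of at most three tests in $\Gamma$ has no common solution in $\{0,1\}^n$.
\item A \emph{clause} node is a sink at which $\Gamma$ contains $\neg\ell$ for every literal $\ell$ of some clause of $\phi$. Here $\ell$ is the test that queries the variable of $\ell$ and accepts only its satisfying value.
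\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:program}
If $\phi$ has a program with $N$ nodes whose tests have cost at most $c$, then $\phi$ has an $\Rlin$ refutation of size $(nN2^c)^{O(1)}$.
\end{proposition}

\begin{proof}
We take $c$ to be an integer. By repeated addition and subtraction, $\Rlin$ can multiply any one equation in a line by an integer $a$ in $O(|a|+1)$ steps. From lines $A\vee\bigvee_u(F_u=0)$ and $\bigvee_v(G_v=0)$ it can derive $A\vee\bigvee_{u,v}(F_u+G_v=0)$, using one step per pair. Applying these operations to the Boolean axioms, one variable at a time, we obtain for any form $F$ a derivation of size polynomial in $n$ and $\wt(F)$ of
\begin{equation}
\label{eq:values}
\bigvee_{v\in F(\{0,1\}^n)}(F-v=0).
\end{equation}

Next we describe each node $\nu$ of a tree by a single equation. At the root put $P_\nu=0$ and $K_\nu=1$. If $\nu$ queries $F$ and $\nu'$ is its child for the value $v$, put
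\[
P_{\nu'}=P_\nu+K_\nu(F-v),\qquad K_{\nu'}=K_\nu(2\wt(F)+1).
\]
By induction, $\wt(P_\nu)<K_\nu\le2^c$, and $P_\nu(x)=0$ exactly when $x$ reaches $\nu$. For a test $T$, let $\langle T\rangle$ be the disjunction of the equations $P_\nu=0$ over its accepting leaves. We need two derivations, each of polynomial size.

First, we can derive $\langle T\rangle\vee\langle\neg T\rangle$. Start from $0=0$, which is~\eqref{eq:values} for the zero form. Then use~\eqref{eq:values} and weakening to replace the equation of each internal node by those of its children.

Second, suppose that tests $T_1,T_2,T_3$, not necessarily distinct, have no common solution. From the lines $A_i\vee\langle T_i\rangle$ we can derive $A_1\vee A_2\vee A_3$. If each $\langle T_i\rangle$ is a single equation $P_i=0$, we derive $A_1\vee A_2\vee A_3\vee(P=0)$ for $P=P_1+2^cP_2+2^{2c}P_3$. This form has no Boolean zero, so subtracting it from each equation of~\eqref{eq:values} for $P$ leaves only nonzero constants, which we delete. In general we apply this step once for each of the at most $2^{3c}$ triples of accepting leaves. Fixing an equation in each of the first two lines, we remove the equations of $\langle T_3\rangle$ one at a time. This eliminates the fixed equation of the second line. Repeating for all of $\langle T_2\rangle$ eliminates the fixed equation of the first line, and we then repeat for all of $\langle T_1\rangle$.

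Finally, working from the sinks to the source, we derive $\bigvee_{T\in\Gamma}\langle\neg T\rangle$ for each node label $\Gamma$. Clause nodes and forget nodes need only weakening. At a branch we apply the second derivation to $T$ and $\neg T$. At a conflict we apply it to the lines $\langle\neg T_i\rangle\vee\langle T_i\rangle$ and weaken. Every label has at most $N$ tests, and the source gives the empty line.
\end{proof}

We use two abbreviations. To \emph{infer} a test $T$ that is implied by at most two tests of the current label, we branch on $T$; the child with $\neg T$ is a conflict. To \emph{read} a tree of cost $c$, we branch on the tests ``$x$ reaches one of the first $k$ leaves'' for $k=1,2,\ldots$ until one holds. Failure of the last test is a conflict. We then infer the test ``$x$ reaches leaf $k$'' and forget the intermediate tests. This takes $O(2^c)$ nodes.

A \emph{subprogram} keeps the tests of the node at which it is entered. When we say that it \emph{adds} certain tests, we mean that each of its paths either ends in a sink or exits with those tests added and its other work forgotten. We merge nodes that have the same label and are at the same stage of the construction. Sizes of subprograms are counted per entry node.

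\section{Cutting Planes}
\label{sec:cp}

For this section and the next, fix an $\RLA$ refutation $\Pi$ of $\phi$ of size at most $S$. We may assume that $n\le S$ and that $S$ exceeds any fixed constant. Every form in $\Pi$ has weight at most $2^S$, and every multiplier has absolute value at most $2^S$.

\subsection{Strip Construction}

For $z\in\mathbb R/\mathbb Z$, let $\|z\|$ be the distance from $z$ to the nearest integer. When we treat $z$ as a real number we mean its representative in $(-1/2,1/2]$. We use parameters
\[
\eta=1/32,\qquad 2^{-S}\le\varepsilon\le2^{-13},\qquad 4S\le b=O(S),
\]
where $b$ is an integer, and we let $M$ be the least power of two with $M\ge(n+1)/\varepsilon$. Every form whose strips we use will have weight at most $2^{3S}\le\varepsilon2^b$.

\begin{definition}
Write $F=\sum_{i=0}^na_ix_i$ with $x_0=1$. For $0\le j\le b$, the $j$-th \emph{strip} of $F$ is
\[
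t_j(F)=\frac1M\sum_{i=0}^n\Big(\big\lfloor Ma_i/2^j\big\rfloor\bmod M\Big)x_i\ \in\ \mathbb R/\mathbb Z .
\]
The strip is \emph{quiet} at $x$ if $\|t_j(F)\|\le\eta$.
\end{definition}

Thus $t_j(F)$ adds up the $\log M$ columns of binary digits just below position $j$, ignoring the carry from lower columns. It is determined by one form of weight at most $(n+1)M$, so any condition on it is a test of cost $O(\log M)$. Each of the $n+1$ roundings changes the sum by less than $1/M$. Hence for every assignment,
\begin{equation}
\label{eq:strip}
\|t_j(F)-F/2^j\|\le\varepsilon .
\end{equation}
In particular $t_b(F)$ is always quiet. Also $t_0(F)=0$ identically.

\begin{definition}
An \emph{estimate} is a pair $(j,v)$ that either equals $(0,0)$ or has $1\le j\le b$, $v\in\frac1M\mathbb Z$ and $\eta<|v|\le3\eta$. We call $j$ its \emph{scale} and refer to the estimate by its \emph{value} $y=2^jv$. A node \emph{holds} this estimate for $F$ if its label contains the tests
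\[
\|t_i(F)-y/2^i\|\le3\varepsilon\qquad\text{for }j\le i\le b.
\]
The estimate makes the atom $F\ge0$ true if $y\ge0$, and makes $F=0$ true if $y=0$. Otherwise it makes the atom false.
\end{definition}

There are $O(bM)$ estimates. By~\eqref{eq:strip}, every assignment that passes the $i$-th test of an estimate satisfies
\begin{equation}
\label{eq:est}
\|(F-y)/2^i\|\le4\varepsilon .
\end{equation}

\subsection{Overview: Following a Refutation with Estimates}

Our program walks backwards through $\Pi$ from the empty line. At each line it holds estimates that make all the atoms false. To take a step, it finds estimates for the atoms used in the inference and moves to a premise that is again false. If there is no such premise, then the estimates violate a rule of arithmetic and we must reach a conflict. For a single addition, a conflict is already visible in one strip of each form. We reduce the other rules to sequences of additions.

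\subsection{Simulating Cutting Planes}

\begin{lemma}
\label{lem:estimate}
For any form $F$ of weight at most $2^{3S}$, there is a subprogram with $(SM)^{O(1)}$ nodes that adds an estimate for $F$.
\end{lemma}

\begin{proof}
Write $t_i=t_i(F)$. By~\eqref{eq:strip} we have $\|t_{i-1}-2t_i\|\le3\varepsilon$. Since $2\eta+3\varepsilon<1/2$, this gives the following fact about real numbers:
\begin{equation}
\label{eq:half}
\text{if $t_i$ is quiet, then }|t_i-t_{i-1}/2|\le3\varepsilon/2 .
\end{equation}

\paragraph{Initialization:}
Branch on whether $t_i$ is quiet, for $i=b,b-1,\ldots,1$, until some strip $t_j$ is not. The case $j=b$ is a conflict. Otherwise read the value $v$ of $t_j$. We have a conflict unless $\eta<|v|\le3\eta$, since $t_{j+1}$ is quiet and $t_j$ is not. If all the strips are quiet, take $(j,v)=(0,0)$. In both cases put $y=2^jv$ and infer the $j$-th test of the estimate.

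\paragraph{Inductive Step:}
For $i=j+1,\ldots,b$, infer the $i$-th test from the $(i-1)$-st test and the fact that $t_i$ is quiet. This is valid because~\eqref{eq:half} gives $|t_i-y/2^i|\le3\varepsilon/2+3\varepsilon/2$.

\paragraph{Size Bound:}
There are $O(bM)$ outcomes of the initialization, each followed by $O(b)$ nodes. Reading a strip takes $O(nM)$ nodes.
\end{proof}

\begin{lemma}
\label{lem:conflict}
Suppose that a node holds estimates $y_k$ for forms $F_k$.
\begin{enumerate}
\item[(a)] If $\sum_ke_kF_k$ is identically zero, where the sum has at most three terms and $e_k=\pm1$, and the numbers $e_ky_k$ are nonnegative and not all zero, then the node is a conflict.
\item[(b)] If $F_1+F_2$ is identically $1$ and $y_1,y_2>0$, then the node is a conflict.
\item[(c)] If $u$ is an integer with $|u|\le\wt(F_1)$ and $\sgn u\ne\sgn y_1$, then some single test of the estimate for $F_1$ fails on every $x$ with $F_1(x)=u$.
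\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), let $i$ be the largest scale of the estimates involved. Suppose that some assignment passes the $i$-th test of each of them.

In (a), the number $z=\sum_ke_ky_k/2^i$ lies in $(\eta,9\eta]$, so $\|z\|>\eta$. But~\eqref{eq:est} gives $\|z\|\le12\varepsilon<\eta$.

In (b), we have $i\ge1$ and the number $z=(y_1+y_2)/2^i$ lies in $(\eta,6\eta]$. By~\eqref{eq:est} we have $\|2^{-i}-z\|\le8\varepsilon$, and therefore $|2^{-i}-z|\le8\varepsilon$. Put $\delta=4\varepsilon2^i$. It follows that $y_1+y_2\le1+2\delta$. It also follows that $2^{-i}>\eta/2$, so $\delta<8\varepsilon/\eta\le\eta$. By~\eqref{eq:est}, each $y_k$ is within $\delta$ of an integer, and this integer is positive since $y_k>\eta$. Hence $y_1+y_2\ge2-2\delta$, which is a contradiction.

For (c), let $j$ be the scale of the estimate and put $\Delta=|u-y_1|$. Since the signs differ, $\Delta>\eta2^j$. Also $\Delta/2^b\le\varepsilon+3\eta\le4\eta$. Take the largest $i\in[j,b]$ with $\Delta/2^i>\eta$. Then $\eta<\Delta/2^i\le4\eta$, so~\eqref{eq:est} fails at this $i$ whenever $F_1(x)=u$.
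\end{proof}

\begin{definition}
Estimates for at most three atoms form a \emph{violation} in each of the following cases: they make $\alpha,\beta$ true and $\gamma$ false for an inference $\alpha,\beta\vdash\gamma$ of $\Pi$; they make every atom of an axiom (A1) or (A2) of $\Pi$ false; or they make a false constant atom of $\Pi$ true.
\end{definition}

\begin{lemma}
\label{lem:violation}
There are subprograms with $(SM)^{O(1)}$ nodes and tests of cost $O(\log M)$ that do the following.
\begin{enumerate}
\item[(i)] Starting from a violation, reach a conflict on every path.
\item[(ii)] Starting from an estimate that makes an atom $\alpha$ of an axiom (A3) false, add $\neg\ell$ for each literal $\ell$ of the corresponding clause that implies $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We obtain new estimates using Lemma~\ref{lem:estimate}. By Lemma~\ref{lem:conflict}(a), the following hold at any node that is not a conflict. An estimate for the zero form is zero. Two estimates for the same form have the same sign. Estimates for $F$ and $-F$ have opposite signs, or are both zero. Finally, if $y$ and $y'$ are estimates for $F$ and $G$ with $yy'\ge0$, then an estimate for $F+G$ has the sign of $y+y'$.

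Given an estimate $y$ for $F$ and an integer $a$ with $|a|\le2^S$, we can therefore add an estimate for $aF$ with the sign of $ay$. We follow the binary expansion of $|a|$, repeatedly doubling the current multiple or adding $F$ to it, and negate at the end if $a<0$. After each step we forget the estimate for the previous multiple.

We now consider each kind of violation. For (R1) and (R2), we add estimates for $aF$, for $a'G$ and for their sum. The last of these makes the conclusion true, so it conflicts with the estimate that makes the conclusion false. A violation of (R4) is already a conflict.

For (R3), the estimate for $F$ is negative, so we can add a positive estimate for $-F$. We next add an estimate for $F+1$. By Lemma~\ref{lem:conflict}(b) it is at most zero, and then so is the estimate that we add for $a(F+1)$. By Lemma~\ref{lem:conflict}(c), an estimate for the constant form $r-a$ is negative. Adding these two forms gives a negative estimate for $aF+r$, which conflicts with the estimate for the premise.

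For (A2), we negate both forms to get positive estimates for $-F$ and $F+1$. These conflict by Lemma~\ref{lem:conflict}(b). An estimate that makes a false constant atom true is a conflict by Lemma~\ref{lem:conflict}(c).

The forms in (A1) and (A3) have weight $O(n)$, so we can read their exact values. By Lemma~\ref{lem:conflict}(c), we have a conflict unless each value has the sign of the corresponding estimate. For (A1), the values that remain falsify an axiom that holds on all of $\{0,1\}^n$, which is a conflict. For (A3), the value falsifies $\alpha$, so we can infer $\neg\ell$ for each literal $\ell$ that implies $\alpha$. This proves (ii).

Each of these subprograms has $O(S)$ stages and holds $O(1)$ new estimates at a time. All the forms used have weight at most $2^{2S+2}\le2^{3S}$.
\end{proof}

\begin{theorem}
\label{thm:cp}
If a CNF formula has an $\RLA$ refutation of size $S$ and width $k\ge1$, then it has an $\Rlin$ refutation of size $S^{O(k)}$. In particular, $\Rlin$ polynomially simulates cutting planes with arbitrary coefficients.
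\end{theorem}

\begin{proof}
Take $\varepsilon=2^{-13}$ and $b=4S$, so that $M=O(S)$. The main nodes of our program consist of a line of $\Pi$ together with estimates making all of its atoms false. There are $S^{O(k)}$ such nodes, and the source is the one for the empty line.

At a line derived from $A\vee\alpha$ and $B\vee\beta$, we add estimates for the forms of $\alpha$ and $\beta$. If one of these atoms is made false, we forget the unneeded estimates and move to the corresponding premise. Otherwise we have a violation and apply Lemma~\ref{lem:violation}(i). We treat the deletion of a constant atom in the same way, and at a weakening we only forget.

At an axiom (A1) or (A2) we have a violation. At an axiom (A3) we apply Lemma~\ref{lem:violation}(ii) to each atom. Every literal of the clause implies some atom of the line, so we reach a clause node. The program is acyclic because we always move to earlier lines. It has $S^{O(k)}$ nodes and tests of cost $O(\log S)$, so Proposition~\ref{prop:program} applies.
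\end{proof}

The clique-coloring formulas have polynomial size $\Rlin$ refutations~\cite{RT} and need exponential size in cutting planes~\cite{Pud}. Hence $\Rlin$ is strictly stronger than cutting planes.

\section{Resolution over Cutting Planes}
\label{sec:rcp}

\subsection{Hash Tree Construction}

We now choose the parameters
\[
h=\lceil\log(4S+1)\rceil,\qquad b=2^h-1,\qquad m=6h,\qquad\tau=\eta2^{-h-1},\qquad\varepsilon=\frac{\tau}{6(2m)^h}.
\]
For large $S$ these meet the requirements of Section~\ref{sec:cp}, and $\log M=O(h\log h)$. Let $\mathbb T=\frac1M\mathbb Z/\mathbb Z$. For a vector $z$ over $\mathbb T$, put $\|z\|=\max_i\|z_i\|$. We say that a matrix $A\in\{0,1\}^{m\times2m}$ \emph{shrinks} $z\in\mathbb T^{2m}$ if $\|Az\|<\|z\|/2$.

\begin{lemma}
\label{lem:matrices}
There are matrices $A_\sigma\in\{0,1\}^{m\times2m}$, indexed by \emph{seeds} $\sigma\in\{0,1\}^m$, such that each $z\in\mathbb T^{2m}$ is shrunk by $A_\sigma$ for at most $2^h$ seeds.
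\end{lemma}

\begin{proof}
Fix $z$ and a coordinate $i$ with $\|z_i\|=\|z\|$. If two $0/1$ rows differ only in position $i$, then their products with $z$ differ by $\pm z_i$, so one of the products has norm at least $\|z\|/2$. A uniformly random matrix therefore shrinks $z$ with probability at most $2^{-m}$. Choose the $2^m$ matrices independently. The probability that at least $k=2^h$ of them shrink $z$ is at most $\binom{2^m}{k}2^{-mk}\le1/k!$. There are only $M^{2m}=2^{O(h^2\log h)}<k!$ vectors $z$.
\end{proof}

Fix such matrices. Arrange the scales $0,\ldots,b$ in order as the leaves of a complete binary tree. We identify each node of height $l$ with the \emph{interval} of $2^l$ scales below it.

\begin{definition}
Given seeds $\sigma_1,\ldots,\sigma_h$, we define a \emph{hash} $H_I(F)\in\mathbb T^m$ for each form $F$ and interval $I$. At a leaf, $H_{\{j\}}(F)=(t_j(F),0,\ldots,0)$. If $I$ has height $l\ge1$ and halves $I_0,I_1$, then
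\[
Z_I(F)=\big(H_{I_0}(F),H_{I_1}(F)\big),\qquad H_I(F)=A_{\sigma_l}Z_I(F).
\]
For such $I$, let $\Good(F,I)$ be the test that $A_{\sigma_l}$ does not shrink $Z_I(F)$. An interval $I$ is \emph{loud} for $F$ if $\|H_I(F)\|>\tau$.
\end{definition}

Modulo $1$, each coordinate of a hash is $1/M$ times a form with coefficients in $[0,M)$. Therefore $H_I(F)$, $Z_I(F)$ and $\Good(F,I)$ are computed by trees of cost $O(m\log M)=O(h^2\log h)$.

\begin{definition}
The \emph{hashed sign} $s(F)\in\{-1,0,1\}$ is computed as follows. If the root interval is not loud, output $0$. Otherwise descend from the root, moving to the upper half of the current interval if that half is loud and to the lower half if it is not. On reaching a leaf $\{i\}$, output $\sgn t_i(F)$.
\end{definition}

This procedure examines $h+1$ hashes and one strip, so it is a tree of cost $O(h^3\log h)$.

\subsection{Overview: One Choice of Seeds for All Atoms}

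The program of Theorem~\ref{thm:cp} is large for wide lines because it must remember which estimate it found for each atom. Once the seeds are fixed, the statement $s(F)<0$ is a single test, and remembering it involves no further choice. One node can then record that all the atoms in a line are false.

We first show that the tests $\Good(F,I)$ force the hashed sign to agree with any estimate. We then show how a program can find seeds that pass these tests for all the forms of $\Pi$ at once. Such seeds exist for each assignment by a union bound, and the weak pigeonhole principle lets the program carry out this counting argument.

\subsection{Correctness of the Hashed Sign}

\begin{lemma}
\label{lem:sign}
Fix the seeds. Suppose that a node holds an estimate $y$ for $F$ and contains $\Good(F,I)$ for every interval $I$ of positive height. Then there is a subprogram with $2^{O(h^3\log h)}$ nodes and tests of cost $O(h^3\log h)$ that adds the test $s(F)=\sgn y$.
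\end{lemma}

\begin{proof}
Let $j$ be the scale of the estimate. We first infer two families of tests, each in order of increasing height $l$.

If $y\ne0$, then for each interval $I$ containing $j$ we infer $\|H_I(F)\|>\eta2^{-l-1}$. At the leaf this follows from the estimate, since $\|t_j(F)\|>\eta-3\varepsilon>\eta/2$. Each later test follows from the previous one and $\Good(F,I)$. These tests imply that every interval containing $j$ is loud.

Call an interval \emph{high} if its least element $k$ satisfies $|y|/2^k\le3\varepsilon$. For each high interval $I$ we infer $\|H_I(F)\|\le6\varepsilon(2m)^l$. A high leaf $\{k\}$ has $k\ge j$, so its test follows from the $k$-th test of the estimate. Both halves of a larger high interval are high, and $\|Az\|\le2m\|z\|$ for every $A\in\{0,1\}^{m\times2m}$. So the test for such an interval follows from the tests for its halves. Since $6\varepsilon(2m)^h=\tau$, these tests imply that no high interval is loud.

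Now read the tree for $s(F)$. Its leaf specifies the values of all the hashes and strips that were examined. If one of these values contradicts an inferred test or a test of the estimate, we have a conflict. We claim that every other leaf outputs $\sgn y$, so that we can infer the required test.

If $y=0$ then the root is high and the output is $0$. If $y\ne0$ then the root is loud and the descent reaches some $\{i\}$. We have $i\ge j$, since otherwise the descent would have passed over an upper half containing $j$, which is loud. Moreover, $i$ is the least element of a loud interval, namely the last upper half that the descent entered, or the root if it entered none. That interval is not high. Hence
\[
3\varepsilon<|y|/2^i\le3\eta,
\]
and the $i$-th test of the estimate forces $t_i(F)$ to have the sign of $y$.

We inferred $O(2^h)$ tests and read one tree of cost $O(h^3\log h)$, which gives the size bound.
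\end{proof}

\subsection{Finding the Seeds}

The next lemma is the weak pigeonhole argument of~\cite{PWW} in the form used in~\cite{Jer,Kor}. We give the proof because we need it for our programs.

\begin{lemma}
\label{lem:avoid}
Let $G:\{0,1\}^d\to\{0,1\}^{2d}$ be a map depending on $x$, such that each value $G(a)$ is computed by a tree of cost at most $c$. There is a subprogram with $2^{O(d^2)}$ nodes and tests of cost $O(dc)$ that finds some $\sigma\in\{0,1\}^{2d}$ and adds the tests $G(a)\ne\sigma$ for all $a\in\{0,1\}^d$.
\end{lemma}

\begin{proof}
Let $G_0(a)$ and $G_1(a)$ be the two halves of $G(a)$. For a bit string $v=v_1\cdots v_k$, let $B(a,v)$ be the first bit of $G_{v_k}(\cdots G_{v_1}(a)\cdots)$. For the empty string this is the first bit of $a$. For $w\in\{0,1\}^d$ put $D(w)=1-B(w,w)$. For a string $u$ of length at most $d$, we say that $a$ \emph{encodes} $u$ at a node if the label contains the tests
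\[
B(a,v)=D(uv)\qquad\text{for all }v\in\{0,1\}^{d-|u|}.
\]
Each of these tests evaluates $G$ at most $2d$ times. We define a recursive subprogram $\Build(u)$ that either finds the required $\sigma$, in which case we leave the whole recursion, or returns a string that encodes $u$.

\paragraph{Initialization:}
If $|u|=d$, branch on $D(u)$. Choose a string $a$ whose first bit is this value, infer the one required test, and return $a$.

\paragraph{Inductive Step:}
If $|u|<d$, run $\Build(u0)$ and then $\Build(u1)$, obtaining $a_0$ and $a_1$. Put $\sigma=(a_0,a_1)$. Branch on the tests $G(a)=\sigma$ for each $a$ in turn. If they all fail, we have found $\sigma$. Otherwise we stop at the first $a$ for which the test holds. For each bit $e$ and each string $v$ of length $d-|u|-1$, we infer
\[
B(a,ev)=D(uev)
\]
from the two tests $G(a)=\sigma$ and $B(a_e,v)=D(uev)$. We forget the other tests added during this call and return $a$.

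\paragraph{End:}
Run $\Build$ on the empty string. If it returns some $a$, then the label contains the test $B(a,a)=D(a)$. No assignment passes this test, so we have a conflict.

\paragraph{Size Bound:}
A node and its label are determined by the current string $u$, at most one stored string for each proper prefix of $u$, and $O(1)$ strings and counters for the current call. This is $O(d^2)$ bits in total.
\end{proof}

\begin{lemma}
\label{lem:seeds}
There is a subprogram with $2^{O(h^2\log h)}$ nodes and tests of cost $O(h^3\log h)$ that finds seeds $\sigma_1,\ldots,\sigma_h$ and adds $\Good(F,I)$ for every form $F$ in $\Pi$ and every interval $I$ of positive height.
\end{lemma}

\begin{proof}
We find the seeds in order. Suppose that we have $\sigma_1,\ldots,\sigma_{l-1}$ and the tests for all heights below $l$. These seeds determine the trees for $Z_I(F)$ for all intervals $I$ of height $l$. There are at most $S2^h\le2^{2h}$ such pairs $(F,I)$, so we can name the triples $(F,I,k)$ with $1\le k\le2^h$ by distinct strings of length $d=3h$.

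Let $G(F,I,k)$ be the $k$-th seed $\sigma$, in lexicographic order, for which $A_\sigma$ shrinks $Z_I(F)$. If there is no such seed, or if a string names no triple, let the value of $G$ be the all-zero seed. Since $m=2d$, this defines a map $\{0,1\}^d\to\{0,1\}^{2d}$. Each of its values is computed by a tree of cost $O(h^2\log h)$. Apply Lemma~\ref{lem:avoid} and call the resulting seed $\sigma_l$.

For each pair $(F,I)$ in turn, read $Z_I(F)$. If $A_{\sigma_l}$ shrinks the vector that we read, then by Lemma~\ref{lem:matrices} it is the $k$-th matrix to do so for some $k\le2^h$. This conflicts with the test $G(F,I,k)\ne\sigma_l$. Otherwise we infer $\Good(F,I)$ and forget the vector. After the last pair we forget the tests about $G$.

Between these stages a label is determined by the seeds found so far, for which there are $2^{O(h^2)}$ choices. Each stage uses $2^{O(h^2\log h)}$ nodes per choice.
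\end{proof}

\subsection{Simulating Resolution over Cutting Planes}

\begin{theorem}
\label{thm:main}
If a CNF formula has an $\RLA$ refutation of size $S$, then it has an $\Rlin$ refutation of size $2^{O(\log^3S\log\log S)}$. In particular, $\Rlin$ quasipolynomially simulates $\RCP$ and Stabbing Planes with arbitrary coefficients.
\end{theorem}

\begin{proof}
Our program begins with Lemma~\ref{lem:seeds}. From then on it keeps the seeds fixed and retains all the tests $\Good(F,I)$. For an atom $\alpha$ of $\Pi$, let $T_\alpha$ be the test $s(F)\ge0$ if $\alpha$ is $F\ge0$, and the test $s(F)=0$ if $\alpha$ is $F=0$.

If a label contains $T_\alpha$ or $\neg T_\alpha$, then we can \emph{certify} this truth value by adding an estimate that gives $\alpha$ the same value. To do so, add an estimate for the form of $\alpha$ using Lemma~\ref{lem:estimate} and apply Lemma~\ref{lem:sign}. An estimate that gives $\alpha$ the other truth value leads to a conflict.

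For each choice of seeds and each line $C$ of $\Pi$ we have one main node. Its label consists of the tests $\Good(F,I)$ and the tests $\neg T_\alpha$ for $\alpha\in C$. We start at the main node for the empty line.

\paragraph{Inductive Step:}
Suppose that $C=A\vee B\vee\gamma$ is derived from $A\vee\alpha$ and $B\vee\beta$. Branch on $T_\alpha$ and $T_\beta$. If either fails, forget the unneeded tests and move to the main node of the corresponding premise. Otherwise certify $T_\alpha$, $T_\beta$ and $\neg T_\gamma$. The three estimates form a violation, and we finish by Lemma~\ref{lem:violation}(i).

If $C$ is obtained by deleting a false constant atom $\alpha$, branch on $T_\alpha$. We either move to the premise or certify a violation. If $C$ is obtained by weakening, forget and move to the premise.

\paragraph{End:}
If $C$ is an axiom (A1) or (A2), certify its at most two atoms and apply Lemma~\ref{lem:violation}(i). If $C$ is an axiom (A3), take its atoms one at a time. For each, certify that it is false, apply Lemma~\ref{lem:violation}(ii), and forget the estimate. This leads to a clause node.

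\paragraph{Size Bound:}
There are at most $2^{hm}S=2^{O(h^2)}$ main nodes. Between main nodes we hold $O(1)$ estimates at a time, and each has $2^{O(h\log h)}$ possible values. Each subprogram that we call has at most $2^{O(h^3\log h)}$ nodes. So the whole program has $2^{O(h^3\log h)}$ nodes, and its tests have cost $O(h^3\log h)$. Since $h=O(\log S)$, the theorem follows from Proposition~\ref{prop:program}.
\end{proof}

\section{Congruences and Lov\'asz--Schrijver Proofs}
\label{sec:other}

We give two further applications by translating other systems into $\RLA$. Both use the following \emph{splitting} step. From $k-P\ge0$, the axiom $(P-k\ge0)\vee(k-1-P\ge0)$ and rule (R4) give $(P-k=0)\vee(k-1-P\ge0)$.

\begin{definition}
For an integer $q\ge2$, \emph{resolution over congruences modulo $q$} is defined like $\Rlin$, except that all arithmetic is modulo $q$ and any linear combination of two congruences may be derived in one step~\cite{PT}. Coefficients lie in $[0,q)$. The size of a proof counts $q$, the coefficients and the multipliers in binary.
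\end{definition}

\begin{corollary}
\label{cor:mod}
For every $q$, a size $S$ refutation of a CNF formula in resolution over congruences modulo $q$ yields an $\Rlin$ refutation of size $2^{O(\log^3S\log\log S)}$. The implied constant does not depend on $q$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to give an $\RLA$ refutation of size $S^{O(1)}$. Replace each congruence $F\equiv0$ by $\bigvee_{k=0}^n(F-kq=0)$. Axioms become weakenings of axioms, and a false constant congruence becomes a disjunction of false constant atoms.

Suppose that $H\equiv0$ is derived from $F\equiv0$ and $G\equiv0$. Then $H=aF+a'G-qQ$ for some form $Q$. We treat each pair of equations $F-kq=0$ and $G-k'q=0$ in turn. Rule (R2) gives $H-qP=0$, where $P=ak+a'k'-Q$. From (A1) we derive $H\ge0$ and $(n+1)q-1-H\ge0$. Combining these with the equation gives $qP\ge0$ and $q(n-P)+(q-1)\ge0$, so (R3) gives $P\ge0$ and $n-P\ge0$. Splitting now yields $\bigvee_{t=0}^n(P-t=0)$, and (R2) turns this into $\bigvee_{t=0}^n(H-tq=0)$.
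\end{proof}

Conversely, an $\Rlin$ refutation of size $S$ remains valid modulo any prime greater than $S$. So, up to a quasipolynomial change in size, no modulus is more useful for refuting CNF formulas than a prime of quasipolynomial magnitude.

\begin{definition}
A line of the Lov\'asz--Schrijver system $\mathrm{LS}_+$~\cite{LS} \emph{with rounding} is an inequality $P\ge0$, where $P$ is an integer polynomial of degree at most two, reduced using $x_i^2=x_i$. The system has the axioms and rules of cutting planes and the axioms $F^2\ge0$ for all forms $F$. It may also multiply a linear line by $x_i$ or $1-x_i$. Let $\phi^\times$ be $\phi$ together with the clauses that define new variables $w_{ij}=x_i\wedge x_j$ for $i<j$.
\end{definition}

An $\Rlin$ refutation of $\phi^\times$ is a refutation of $\phi$ by resolution over quadratic equations with unary coefficients.

\begin{corollary}
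If $\phi$ has a size $S$ refutation in $\mathrm{LS}_+$ with rounding, with coefficients written in binary, then $\phi^\times$ has an $\Rlin$ refutation of size $S^{O(1)}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:cp}, it suffices to give an $\RLA$ refutation of $\phi^\times$ of polynomial size and constant width. For forms $F,G$ in the original variables, let $F\circ G$ be their product with $x_i^2$ replaced by $x_i$ and $x_ix_j$ replaced by $w_{ij}$. We linearize every line in this way. Only the multiplications and the square axioms need attention.

When $F$ is $1$ or a variable, the lines
\[
(x_i-1=0)\vee(x_i\circ F=0)\qquad\text{and}\qquad(x_i=0)\vee(x_i\circ F-F=0)
\]
have constant length derivations from the defining clauses and (A1). By (R2) we obtain them for every $F$. Considering the two values of $x_i$, we can then derive $x_i\circ F\ge0$ and $(1-x_i)\circ F\ge0$ from $F\ge0$, and $x_i\circ F=0$ from $F=0$. This handles multiplication. Taking linear combinations, $F\ge0$ gives $G\circ F\ge0$ whenever $G$ has nonnegative coefficients, and $F=0$ gives $G\circ F=0$ for every $G$.

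It remains to derive $F\circ F\ge0$. By (A2), and by replacing $F$ with $-F$ in the second case, it is enough to derive it from $F\ge0$. Let $F_j$ be obtained by dividing each coefficient of $F$ by $2^j$ and rounding down. Then $F=2^jF_j+R_j$, where $R_j$ has nonnegative coefficients, and $F_{j-1}-2F_j$ has coefficients in $\{0,1\}$. For $j=S+1$ the form $F_j$ has no positive coefficient, so we can derive $n-F_j\ge0$.

Given $n-F_j\ge0$, split off the cases $F_j-v=0$ for $v=n,\ldots,0$, finishing each case before starting the next. In each of them we derive
\[
F\circ F=2^j(F_j-v)\circ F+(2^jv+R_j)\circ F\ge0 .
\]
The remaining case is $-F_j-1\ge0$. It gives $n-F_{j-1}\ge0$ if $j>0$, and contradicts $F\ge0$ if $j=0$. Every line of this derivation has $O(1)$ atoms.
\end{proof}

\section{Discussion}

The known simulation of inequalities by $\Rlin$ lists every value of a linear form, and so it depends on the coefficients being small. We have shown that this dependence can be avoided on CNF formulas. Disjunctions of small equations can carry out all cutting planes reasoning at polynomial cost, and all $\RCP$ reasoning at quasipolynomial cost. For lower bounds, this means that an argument against $\Rlin$ may use the smallness of its coefficients freely and, if it gives a strong enough bound, will still apply to $\RCP$. Exponential lower bounds have recently been obtained for resolution over parities~\cite{Bra}, but we know of no superpolynomial lower bound for $\Rlin$ on CNF formulas.

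We have not shown that the simulation of $\RCP$ can be made polynomial. Our argument loses a superpolynomial factor in the precision of the strips, in the cost of the hashed sign, and in the weak pigeonhole principle. The last of these appears to be the hardest to avoid.

Our simulations also rely on disjunctions of \emph{equations}, since a condition on a strip is a condition on a small form modulo $M$. Such a condition is not in general a short disjunction of inequalities. Our results therefore do not determine the relative strength of $\mathrm{R(CP^*)}$ and $\RCP$.

\begin{thebibliography}{99}

\bibitem{SP} P.~Beame, N.~Fleming, R.~Impagliazzo, A.~Kolokolova, D.~Pankratov, T.~Pitassi and R.~Robere. Stabbing planes. In \emph{Proc.\ ITCS}, 2018.

\bibitem{BL} P.~Beame and V.~Liew. Toward verifying nonlinear integer arithmetic. \emph{J.\ ACM}, 66(3), 2019. arXiv:1705.04302.

\bibitem{BPR} M.~L. Bonet, T.~Pitassi and R.~Raz. Lower bounds for cutting planes proofs with small coefficients. \emph{J.\ Symbolic Logic}, 62(3), 1997.

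\bibitem{Bra} K.~Braun. An exponential lower bound for the bit pigeonhole principle in resolution over parities. arXiv:2609.23015, 2026.

\bibitem{CCT} W.~Cook, C.~R. Coullard and Gy.~Tur\'an. On the complexity of cutting-plane proofs. \emph{Discrete Applied Mathematics}, 18(1), 1987.

\bibitem{dRMNPRV} S.~F. de Rezende, O.~Meir, J.~Nordstr\"om, T.~Pitassi, R.~Robere and M.~Vinyals. Lifting with simple gadgets and applications to circuit and proof complexity. In \emph{Proc.\ FOCS}, 2020.

\bibitem{Goe} A.~Goerdt. Cutting plane versus Frege proof systems. In \emph{Proc.\ CSL}, 1990.

\bibitem{GHR} M.~Goldmann, J.~H{\aa}stad and A.~Razborov. Majority gates vs.\ general weighted threshold gates. \emph{Computational Complexity}, 2, 1992.

\bibitem{Hof} T.~Hofmeister. A note on the simulation of exponential threshold weights. In \emph{Proc.\ COCOON}, 1996.

\bibitem{IMP} R.~Impagliazzo, S.~Mouli and T.~Pitassi. The surprising power of constant depth algebraic proofs. In \emph{Proc.\ LICS}, 2020.

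\bibitem{Jer} E.~Je\v{r}\'abek. Dual weak pigeonhole principle, Boolean complexity, and derandomization. \emph{Annals of Pure and Applied Logic}, 129, 2004.

\bibitem{Kor} O.~Korten. The hardest explicit construction. In \emph{Proc.\ FOCS}, 2021.

\bibitem{Kra} J.~Kraj\'{\i}\v{c}ek. Discretely ordered modules as a first-order extension of the cutting planes proof system. \emph{J.\ Symbolic Logic}, 63(4), 1998.

\bibitem{LS} L.~Lov\'asz and A.~Schrijver. Cones of matrices and set-functions and 0--1 optimization. \emph{SIAM J.\ Optimization}, 1(2), 1991.

\bibitem{MPW} A.~Maciel, T.~Pitassi and A.~R. Woods. A new proof of the weak pigeonhole principle. \emph{J.\ Computer and System Sciences}, 64(4), 2002.

\bibitem{New} I.~Newman. Private vs.\ common random bits in communication complexity. \emph{Information Processing Letters}, 39(2), 1991.

\bibitem{Nis} N.~Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, volume~1, 1993.

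\bibitem{PWW} J.~B. Paris, A.~J. Wilkie and A.~R. Woods. Provability of the pigeonhole principle and the existence of infinitely many primes. \emph{J.\ Symbolic Logic}, 53(4), 1988.

\bibitem{PT} F.~Part and I.~Tzameret. Resolution with counting: dag-like lower bounds and different moduli. \emph{Computational Complexity}, 30, 2021.

\bibitem{Pud} P.~Pudl\'ak. Lower bounds for resolution and cutting plane proofs and monotone computations. \emph{J.\ Symbolic Logic}, 62(3), 1997.

\bibitem{RT} R.~Raz and I.~Tzameret. Resolution over linear equations and multilinear proofs. \emph{Annals of Pure and Applied Logic}, 155(3), 2008.

\end{thebibliography}
\end{document}
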